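\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\TC}{\mathsf{TC}}
\DeclareMathOperator{\cat}{\mathsf{cat}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\pr}{\mathrm{pr}}
\renewcommand{\bar}[1]{\overline{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\setlength{\parindent}{0cm}
\setlength{\parskip}{3pt}

\title[Topological complexity of three-manifolds]{The topological complexity of closed orientable three-manifolds}
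\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the topological complexity of every closed orientable three-manifold. It is $6$ or $7$, except for the three-sphere, real projective space, the three-torus and the connected sums of copies of $S^1\times S^2$. The distinction between $6$ and $7$ is governed by coprimality conditions on exceptional fibers and on the orders of the spherical summands. As applications, the topological complexity of such a manifold depends only on its fundamental group, and it is monotone under maps of degree one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

\subsection*{Sectional categories of three-manifolds}

Farber's topological complexity $\TC(Y)$ of a space $Y$ is the least number of open sets which cover $Y\times Y$ and over each of which the endpoint fibration of the free path space has a section \cite{Far}. It is tied to the Lusternik-Schnirelmann category by $\cat(Y)\le \TC(Y)\le 2\cat(Y)-1$. We use the unreduced versions of both invariants, so a closed three-manifold has $\TC\le 7$.

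The category of closed three-manifolds was found by G\'omez-Larra\~naga and Gonz\'alez-Acu\~na \cite{GG}. It equals $2$, $3$ or $4$ according as the fundamental group is trivial, non-trivial and free, or not free. In \cite[Section 6]{Mes}, Mescher used weights of cohomology classes to prove $5\le\TC(M)\le 7$ for closed oriented three-manifolds that are neither rational homology spheres nor dominated by products. He pointed out that a counterpart of \cite{GG} for topological complexity was missing. The present article supplies it for orientable manifolds. The applications to closed geodesics in \cite{Mes} are not pursued here.

Several families have been treated before. Lens spaces were studied by Farber and Grant \cite{FG} and by Cohen and Vandembroucq \cite{CV3}, and upper bounds from circle actions and central subgroups are due to Grant \cite{Gra}. The value $7$ was obtained by Dranishnikov \cite{Dra} for hyperbolic manifolds, by Cohen and Vandembroucq \cite{CV2} for connected sums of projective spaces, and by Iwase and Miyata \cite{IM} and Minowa \cite{Min} for quaternionic space forms. Results on relatively hyperbolic groups, free products and connected sums are contained in \cite{Li,DS,Neo}. Daundkar, Santhanam and Thandar \cite{DST} have bounds for aspherical Seifert manifolds, and exact values for some families of them. To our knowledge, the general case has remained open.

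\subsection*{The classification}

We write $Q_{8j}$, $j\ge1$, for the binary dihedral group of order $8j$. The following is our main result.

\begin{theo}\label{main}
Let $M$ be a closed connected orientable three-manifold.
\begin{enumerate}[(1)]
\item If $M=S^3$, then $\TC(M)=2$.
\item If $M$ is $\RP^3$, $T^3$ or $S^1\times S^2$, then $\TC(M)=4$.
\item If $M=\#_k(S^1\times S^2)$ with $k\ge2$, then $\TC(M)=5$.
\item If $M$ is none of the above, then $\TC(M)\in\{6,7\}$. It holds that $\TC(M)=6$ if and only if $M$ is the connected sum of $k\ge0$ copies of $S^1\times S^2$ and a manifold of one of the following types:
\begin{enumerate}[(a)]
\item an aspherical Seifert manifold over an orientable base whose exceptional fibers (if any) have pairwise coprime multiplicities;
\item a connected sum of one or more spherical manifolds whose fundamental groups have pairwise coprime orders, none of these groups being of the form $Q_{8j}\times\ZZ_m$.
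\end{enumerate}
\end{enumerate}
\end{theo}

For example, the Poincar\'e sphere and all other non-trivial Seifert fibered homology spheres have $\TC=6$, and so has $L(3,1)\#L(5,1)$. The value is $7$ for $L(3,1)\#L(6,1)$, for all orientable flat manifolds other than $T^3$, and for all aspherical manifolds that are not Seifert fibered. Some general consequences are collected in Corollary \ref{final}.

\subsection*{Bounds from centralizers}

Let $\pi=\pi_1(M)$ and let $\pi\times\pi$ act by left and right multiplication on the full simplex $X$ spanned by $\pi$. A motion planner with $k+1$ domains pushes the fundamental class of $M\times M$ into the $k$-skeleton of $X$. This point of view is due to Farber, Grant, Lupton and Oprea \cite{FGLO}, see also \cite{BCE}. It builds on the canonical class of Costa and Farber \cite{CF}, whose top power was turned into a homological invariant in \cite{CV1,CV3}.

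The stabilizers of the simplices of $X$ are centralizers in $\pi$. The idea of reading off lower bounds from centralizers comes from Farber and Mescher \cite{FM} and from Dranishnikov \cite{Dra}. We apply it to all three-manifold groups. Three further arguments are needed:
\begin{itemize}
\item for Seifert manifolds, we localize the top obstruction at pairs of exceptional fibers;
\item for the binary octahedral and icosahedral groups, we show that the relevant filtration skips a step;
\item for free fundamental groups, we exploit the action of $\pi$ on $\pi_2(M)$.
\end{itemize}

\subsection*{Structure of the article}

Section \ref{SecDefs} introduces two invariants $\nu$ and $\mu$, which bound $\TC$ from below and from above. Section \ref{SecSing} describes the sets of simplices with non-trivial stabilizers. Aspherical manifolds are treated in Section \ref{SecAsph}, circle actions and spherical manifolds in Section \ref{SecSph}, and connected sums in Section \ref{SecSums}. The proof of Theorem \ref{main} is assembled in Section \ref{SecProof}.

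\subsection*{Notation}

Three-manifolds are closed, connected and oriented. We use the prime decomposition, geometrization and the theory of Seifert manifolds as presented in \cite{AFW,Sco,Orl}. Homology has integer coefficients unless others are indicated. Equivariant (co)homology is that of the Borel construction, see \cite[Chapter VII]{Bro}. We denote centralizers by $C(\cdot)$ and normalizers by $\Nm(\cdot)$, and we write $\Delta A=\{(a,a)\mid a\in A\}$.

\section{Definitions and basic properties}\label{SecDefs}

In this section, $\pi$ is a group and $G:=\pi\times\pi$.

For $D\subset\pi$ let $X(D)$ be the simplicial set whose set of $k$-simplices is $D^{k+1}$, identified with its realization. It is contractible if $D\neq\varnothing$. We let $G$ act on $X:=X(\pi)$ by $(a,b)\cdot g=agb^{-1}$. Given a simplex $\sigma=(g_0,\dots,g_k)$, put $\pi_\sigma:=\langle g_0^{-1}g_1,\dots,g_0^{-1}g_k\rangle$. The stabilizer of $\sigma$ is
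\begin{equation}\label{stab}
G_\sigma=\{(g_0bg_0^{-1},b)\mid b\in C(\pi_\sigma)\}.
\end{equation}
If $b\in C(\pi_\sigma)$, then $\sigma$ lies in $X(g_0C(b))$. We call $\sigma$ \emph{singular} if $G_\sigma\ne1$.

Let $Y\subset X$ be an invariant subcomplex. A class in $H_*(G;B)=H^G_*(X;B)$ \emph{lifts to $Y$} if it comes from $H_*^G(Y;B)$. A class in $H^*(G;B)$ \emph{vanishes on $Y$} if its image in $H^*_G(Y;B)$ is zero.

\begin{definition}
Let $z\in H_3(\pi)$.
\begin{enumerate}[(1)]
\item $\nu(\pi,z)\in\{0,\dots,6\}$ is the least $k$ such that $z\times z$ lifts to the skeleton $X^{(k)}$.
\item $\mu(\pi,z)$ is the image of $z\times z$ under the natural map $H_6(G)=H_6^G(X)\to H_6(X/G)$.
\end{enumerate}
For a three-manifold $M$ with fundamental group $\pi$, let $z_M\in H_3(\pi)$ be the image of $[M]$. We put $\nu(M):=\nu(\pi,z_M)$ and $\mu(M):=\mu(\pi,z_M)$.
\end{definition}

A homomorphism $\varphi:\pi\to\pi'$ induces an equivariant simplicial map $X(\pi)\to X(\pi')$. Hence $\mu(\pi,z)$ is mapped to $\mu(\pi',\varphi_*z)$, and
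\begin{equation}\label{mono}
\nu(\pi,z)\ge\nu(\pi',m\varphi_*z)\qquad\text{for all }m\in\ZZ.
\end{equation}

We recall how motion planners are related to $X$. Let $U_0,\dots,U_k\subset M\times M$ be open sets with sections $s_i$ of the path fibration, and let $\widetilde M$ be the universal cover. If $(x,y)\in\widetilde M\times\widetilde M$ lies over $U_i$, then the path given by $s_i$ has a lift from $x$ to $gy$ for a unique $g\in\pi$. Thus the preimage of $U_i$ is a disjoint union of open sets $\widetilde U_{i,g}$, and
\begin{equation}\label{htpy}
\pr_1\simeq g\circ\pr_2:\ \widetilde U_{i,g}\to\widetilde M .
\end{equation}
Let $J$ be the join of $k+1$ copies of $\pi$, with vertices $(i,g)$. For a simplex $\sigma$ of $J$, let $\widetilde U_\sigma$ be the intersection of the sets belonging to its vertices. The group $G$ acts freely on
$$W:=\bigcup_\sigma\sigma\times\widetilde U_\sigma\subset J\times\widetilde M\times\widetilde M,$$
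and the projection $W/G\to U_0\cup\dots\cup U_k$ is a homotopy equivalence. Forgetting the indices $i$, we obtain equivariant maps
\begin{equation}\label{nerve}
W\to J\to X^{(k)}.
\end{equation}

\begin{prop}\label{bounds}
Let $M$ be a three-manifold. Then $\TC(M)\ge\nu(M)+1$. If $\mu(M)=0$, then $\TC(M)\le6$.
\end{prop}
\begin{proof}
The first claim follows by applying \eqref{nerve} to a cover of $M\times M$.

Let $I\subset\ZZ\pi$ be the augmentation ideal. The canonical class $\mathfrak v\in H^1(M\times M;I)$ of Costa and Farber is induced by the equivariant cocycle $(g_0,g_1)\mapsto g_1-g_0$ on $X$. By \cite{CF}, $\TC(M)=7$ if and only if $\mathfrak v^6\neq0$. The element $\mathfrak v^6\cap[M\times M]\in(I^{\otimes6})_G$ is the value of the sixth power of this cocycle on a cycle of $C_6(X)_G$ that represents $\mu(M)$. It is zero if $\mu(M)=0$, and then $\mathfrak v^6=0$ by Poincar\'e duality.
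\end{proof}

\begin{lemma}\label{criteria}
Let $Y\subset X$ be an invariant subcomplex and let $z\in H_3(\pi)$.
\begin{enumerate}[a)]
\item If $z\times z$ lifts to $Y$ and $w\in H^*(G;B)$ vanishes on $Y$, then $w\cap(z\times z)=0$. If in addition $z=z_M$ with $M$ aspherical, then $w=0$.
\item If $Y$ contains all singular simplices and $z\times z$ does not lift to $Y$, then $\nu(\pi,z)=6$.
\item Let $Z\subset\pi$ be central and put $\bar G:=G/\Delta Z$. Assume that $\bar G$ acts freely on $X\setminus Y$. If $w\in H^k(\bar G;B)$ vanishes on $Y$, then its pullback to $G$ vanishes on $X^{(k-1)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part a) follows from the naturality of cap products and Poincar\'e duality. Part b) holds because $H_6^G(X^{(5)}\cup Y,Y)=0$, the relative cells being free and of dimension at most five. In c), the class $w$ comes from $H^k_{\bar G}(X,Y;B)$, and $H^k_{\bar G}(X^{(k-1)}\cup Y,Y;B)=0$ for the same reason.
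\end{proof}

\section{Singular sets}\label{SecSing}

By \eqref{stab}, every singular simplex lies in a coset of a centralizer. In this section we collect what is needed to compute with unions of such cosets. For a subgroup $K\subset\pi$, the stabilizer of $X(K)$ in $G$ is
$$V_K:=\{(a,b)\in\Nm(K)\times\Nm(K)\mid ab^{-1}\in K\}.$$

\begin{lemma}\label{glue}
Let $\pi_0\subset\pi$ be a normal subgroup. Let $\K$ be a conjugation-invariant set of subgroups, not contained in $\pi_0$, such that $K\cap K'\subset\pi_0$ for distinct $K,K'\in\K$. Put
$$S_0:=\bigcup_{g\in\pi}X(g\pi_0),\qquad S:=S_0\cup\bigcup_{g\in\pi,\,K\in\K}X(gK).$$
\begin{enumerate}[a)]
\item For every $G$-module $B$, it holds that $H_*^G(S_0;B)=H_*(V_{\pi_0};B)$ and
$$H^G_*(S,S_0;B)=\bigoplus_K H_*(V_K,V_K\cap V_{\pi_0};B),$$
where $K$ runs through representatives of the conjugacy classes in $\K$. The analogous formulas hold in cohomology. They also hold for $G/\Delta Z$ in place of $G$, if $Z$ is a central subgroup contained in $\pi_0$.
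\item If $\pi_0=1$, then a class in $H^*(G;\FF_p)$ which restricts to zero on $\Delta\pi$ and on all $V_K$ vanishes on $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
The components of $S_0$ are contractible and permuted transitively, with stabilizer $V_{\pi_0}$. A simplex of $S$ which is not in $S_0$ lies in exactly one of the $X(gK)$. The components of $X(K)\cap S_0$ are contractible and permuted transitively by $V_K$, with stabilizer $V_K\cap V_{\pi_0}$. Part a) now follows from Shapiro's lemma.

If $\pi_0=1$, then $V_{\pi_0}=\Delta\pi$, and $V_K\cap\Delta\pi=\Delta\Nm(K)$ is a retract of $V_K$. So $H_*(V_K;\FF_p)$ maps onto the relative group in a). Hence $H_*^G(S;\FF_p)$ is generated by the images of the homology of $\Delta\pi$ and of the $V_K$. This gives b).
\end{proof}

\begin{lemma}\label{isolated}
Let $\Gamma$ act isometrically and properly discontinuously on a complete simply connected $d$-manifold $E$ of non-positive curvature. Assume that each non-trivial element of finite order has exactly one fixed point. Then the restriction map
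$$H^k(\Gamma;\FF_p)\to\prod_F H^k(F;\FF_p),$$
where $F$ runs through the conjugacy classes of non-trivial point stabilizers, is surjective for $k=d$ and bijective for $k>d$.
\end{lemma}
\begin{proof}
The set $E_0$ of points with non-trivial stabilizer is discrete, and $H^k_\Gamma(E,E_0;\FF_p)=H^k(E/\Gamma,E_0/\Gamma;\FF_p)=0$ for $k>d$. Apply the exact sequence of the pair.
\end{proof}

The last construction of this section concerns the group $\VV:=\ZZ_2\times\ZZ_2$. Let $Y_\VV\subset X(\VV)$ be the union of the $X(gA)$, where $g\in\VV$ and $A$ has order two. Translation is a free action of $\VV$ on $Y_\VV$, and
\begin{equation}\label{klein}
Y_\VV/\VV=B\ZZ_2\vee B\ZZ_2\vee B\ZZ_2 .
\end{equation}
Given a homomorphism $\delta:\pi\to\VV$, define $d:G\to\VV$ by $d(a,b)=\delta(a)-\delta(b)$. The simplices $\sigma$ for which $\delta(\pi_\sigma)$ is cyclic form a subcomplex $S_\delta\subset X$, and $\delta$ induces a $d$-equivariant map $S_\delta\to Y_\VV$. Thus, if $w\in H^*(\VV;B)$ restricts to zero on the space \eqref{klein}, then $d^*w$ vanishes on $S_\delta$.

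\section{Aspherical manifolds}\label{SecAsph}

In this section, $M$ is an aspherical three-manifold and $\pi=\pi_1(M)$, so that $\pi$ is torsion-free. We begin with the cases in which $\nu(M)$ is maximal.

\subsection{Manifolds without circle actions}

\begin{prop}\label{nonseifert}
If $M$ is not Seifert fibered, then $\nu(M)=6$.
\end{prop}
\begin{proof}
We first construct a subcomplex $S_1$ with $H_6^G(S_1)=0$. If $M$ is hyperbolic, let $S_1=X^{(0)}$, so that $H_6^G(S_1)=H_6(\pi)=0$. In this case all centralizers of non-trivial elements are cyclic, and we let $\K$ be the set of these centralizers.

If $M$ is not hyperbolic, it has a non-trivial JSJ decomposition. (A Sol manifold is cut along one torus.) Let $T$ be its Bass-Serre tree. The stabilizers $\pi_v$ and $\pi_e$ of vertices and edges have cohomological dimension two. By a theorem of Jaco-Shalen and Johannson \cite[Section 2.5]{AFW}, the centralizer of a non-trivial element of $\pi$ is cyclic or fixes a vertex of $T$. Let $\K$ be the set of those centralizers of non-trivial elements which fix no vertex, and put $S_1:=\bigcup_{g,v}X(g\pi_v)$. A simplex $\sigma$ lies in a coset of $\pi_v$ exactly if $v$ belongs to the subtree fixed by $\pi_\sigma$. Since non-empty trees are acyclic, the sequence
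$$0\to\bigoplus_{(e,\,g\pi_e)}C_*(X(g\pi_e))\to\bigoplus_{(v,\,g\pi_v)}C_*(X(g\pi_v))\to C_*(S_1)\to0$$
is exact. The summands are permuted by $G$, with stabilizers conjugate to $\pi_e\times\pi_e$ and $\pi_v\times\pi_v$. These groups have cohomological dimension four, so $H_6^G(S_1)=0$.

In both cases the members of $\K$ are maximal infinite cyclic subgroups. They intersect each other and all the $\pi_v$ trivially. Each $K\in\K$ has index at most two in its torsion-free normalizer, so $\Nm(K)=K$ and $V_K\cong\ZZ^2$. The complex $S':=S_1\cup\bigcup X(gK)$ contains all singular simplices, and $X(gK)\cap S_1$ consists of vertices. By excision and Lemma \ref{glue}.a) with $\pi_0=1$, it follows that $H^G_6(S',S_1)=0$. Hence $H_6^G(S')=0$, and Lemma \ref{criteria}.b) applies.
\end{proof}

For a Seifert manifold, we denote the class of a regular fiber by $h$ and the orbifold group of the base by $\Gamma:=\pi/\langle h\rangle$. This group acts on a Euclidean or hyperbolic plane $E$, and it contains no reflections since $M$ is orientable.

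\begin{prop}\label{nonorbase}
If $M$ is Seifert fibered over a non-orientable base and is not flat, then $\nu(M)=6$.
\end{prop}
\begin{proof}
The group $\pi_0:=C(h)$ has index two. The elements outside $\pi_0$ invert $h$ and act on $E$ by glide reflections. For each axis $L$ of such a glide reflection, let $K_L\subset\pi$ consist of the elements which preserve $L$ and act on it by a translation. Distinct groups $K_L$ intersect inside $\pi_0$, and $\Nm(K_L)$ is virtually $\ZZ^2$. Let $S_0\subset S$ be as in Lemma \ref{glue}.

We claim that $S$ contains every singular simplex $\sigma$. Let $c\ne1$ centralize $\pi_\sigma$. We may assume that there is $g\in\pi_\sigma\setminus\pi_0$, with axis $L$. Then $c\in K_L\setminus\langle h\rangle$, so $c^2$ translates $L$ non-trivially. If $E$ is hyperbolic, everything that commutes with $c^2$ lies in $K_L$. If $E$ is Euclidean, then $M$ is a Nil manifold. An element of $\pi_\sigma\cap\pi_0$ commutes with $c^2$, so it acts on $E$ by a translation. In a Nil manifold group, lifts of translations commute only if the translations are parallel. Thus $\pi_\sigma\subset K_L$ in both cases, which proves the claim.

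The groups $V_{K_L}$ have cohomological dimension four, so $H^G_6(S,S_0)=0$ by Lemma \ref{glue}.a). Every class in $H_6(G)$ that lifts to $S$ therefore comes from the index two subgroup $V_{\pi_0}$, and is an even multiple of $[M\times M]$. Apply Lemma \ref{criteria}.b).
\end{proof}

Five of the six orientable flat manifolds are Seifert fibered over an orientable base. The remaining one is the Hantzsche-Wendt manifold.

\begin{prop}\label{HW}
If $M$ is the Hantzsche-Wendt manifold, then $\nu(M)=6$.
\end{prop}
\begin{proof}
Let $\delta:\pi\to\VV$ be the holonomy homomorphism. If $c\neq1$, then $c^2$ is a non-zero translation, whose vector is fixed by $\delta(C(c))$. The whole group $\VV$ fixes no non-zero vector, so $\delta(C(c))$ is cyclic. Hence $S_\delta$ contains all singular simplices.

Let $\Phi=\ZZ_2*\ZZ_2*\ZZ_2$ be the fundamental group of \eqref{klein}. The kernel $F$ of $\Phi\to\VV$ is free. Put $L:=F/[F,F]$, and let $\varepsilon\in H^2(\VV;L)$ be the class of the extension
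$$0\to L\to\Phi/[F,F]\to\VV\to1 .$$
Since $H_1(\Phi;\QQ)=0$, we have $L^\VV=0$. Since $H_2(\Phi)=0$, the transgression $H_2(\VV)=\ZZ_2\to L_\VV$ is injective, so $\varepsilon\ne0$. The class $\varepsilon$ pulls back to zero on $\Phi$, and therefore $d^*\varepsilon$ vanishes on $S_\delta$. By parts a) and b) of Lemma \ref{criteria}, it suffices to show that $d^*\varepsilon\neq0$.

Otherwise, $d$ lifts to a homomorphism $G\to\Phi/[F,F]$. The images $\Phi_1$ and $\Phi_2$ of the two factors of $G$ commute, and each of them maps onto $\VV$. Then $\Phi_1\cap L\subset L^\VV=0$. So $\Phi_1$ splits the extension, contradicting $\varepsilon\ne0$.
\end{proof}

\subsection{Seifert manifolds over orientable bases}

Let now the base be orientable, so that $h$ is central. We denote the exceptional fibers by $q_1,\dots,q_r\in\pi$ and their multiplicities by $\alpha_1,\dots,\alpha_r$, with $q_l^{\alpha_l}=h$. Let $\Gamma_l\cong\ZZ_{\alpha_l}$ be the image of $\langle q_l\rangle$ in $\Gamma$. The centralizer in $\Gamma$ of a non-trivial element is abelian. It is a conjugate of some $\Gamma_l$, an infinite cyclic group if $E$ is hyperbolic, or the translation lattice if $E$ is Euclidean. Distinct centralizers of non-trivial elements intersect trivially.

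\begin{prop}\label{noncoprime}
If a prime $p$ divides $\alpha_i$ and $\alpha_j$ for some $i\ne j$, then $\nu(M)=6$.
\end{prop}
\begin{proof}
We use coefficients in $\FF_p$. By Lemma \ref{isolated}, there are classes $u'\in H^3(\Gamma)$ and $v'\in H^2(\Gamma)$ which are non-zero on $\Gamma_i$ and zero on all other $\Gamma_l$. In the same way, choose $u''\in H^3(\Gamma)$ and $v''\in H^4(\Gamma)$ which are non-zero on $\Gamma_j$ only.

We first show that $u'$ pulls back non-trivially to $M$. Let $e\in H^2(\Gamma)$ be the Euler class of the extension $\pi\to\Gamma$. It generates each $H^2(\Gamma_l)$, as $\pi$ is torsion-free. If $u'$ pulled back to zero, the Gysin sequence would give $u'=ex$ for a homomorphism $x:\Gamma\to\FF_p$. This $x$ would be non-zero on $\Gamma_i$ and zero on all other $\Gamma_l$. That is impossible, because a product of generators of $\Gamma_1,\dots,\Gamma_r$ is a product of commutators. The same argument applies to $u''$.

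Let $D_{kl}\subset\Gamma_k\times\Gamma_l$ be the cyclic group of pairs of rotations with equal angles. The order of $D_{ij}$ is divisible by $p$, and $v'\times v''$ restricts to a generator of $H^6(D_{ij})$. So there is $\lambda\in\FF_p$ such that
$$u:=u'\times u''-\lambda\,v'\times v''\in H^6(\Gamma\times\Gamma)$$
restricts to zero on $D_{ij}$. It is zero on all other $D_{kl}$ as well. If $z\in H_3(\Gamma;\ZZ)$ is the image of $z_M$, then $u(z\times z)=u'(z)u''(z)\ne0$.

We apply Lemma \ref{glue}.b) to the group $\Gamma$ and the set $\K$ of centralizers of its non-trivial elements. If $K\in\K$ is finite, then $V_K=K\times K$, and $u$ is zero on it because $i\ne j$. If $K$ is infinite, then the non-trivial torsion elements of $V_K$ are pairs of non-trivial rotations with equal angles. Indeed, in the Euclidean case the two entries have the same linear part, and in the hyperbolic case both are half-turns. The non-trivial torsion elements of $\Delta\Gamma$ are of this form as well. Thus every finite subgroup of $V_K$ or $\Delta\Gamma$ is conjugate into some $D_{kl}$. Lemma \ref{isolated}, applied to $E\times E$, shows that $u$ is zero on $V_K$ and on $\Delta\Gamma$.

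Hence $u$ vanishes on the singular simplices of $X(\Gamma)$. Lemma \ref{criteria} gives $\nu(\Gamma,z)=6$, and the claim follows from \eqref{mono}.
\end{proof}

\begin{prop}\label{coprime}
If the $\alpha_l$ are pairwise coprime and $M\neq T^3$, then $\nu(M)\ge5$.
\end{prop}
\begin{proof}
The orientable Euclidean orbifolds with cone points have the multiplicities $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. So either $E$ is hyperbolic or $M$ is a non-trivial circle bundle over $T^2$. In both cases $Z:=\langle h\rangle$ is the center of $\pi$. The centralizers of non-central elements are abelian of rank at most two, and distinct ones intersect in $Z$. Let $\K$ be the set of these centralizers, let $\pi_0=Z$, and let $S$ be as in Lemma \ref{glue}. Then $\bar G:=G/\Delta Z$ acts freely on $X\setminus S$.

The group $V_Z/\Delta Z\cong\ZZ\times\Gamma$ and its subgroups have rational cohomological dimension at most three. For $K\in\K$, the group $\Nm(K)$ is virtually polycyclic of Hirsch length at most three. Hence $V_K/\Delta Z$ is virtually polycyclic of Hirsch length at most four. By Lemma \ref{glue}.a), we obtain $H^5_{\bar G}(S;B)=0$ for the module $B:=\QQ\bar G$.

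By Poincar\'e duality and Shapiro's lemma, $H^k(G;B)\cong H_{6-k}(\Delta Z;\QQ)$. This is zero for $k\le4$ and non-zero for $k=5$. In the Gysin sequence
$$H^{k-2}(\bar G;B)\to H^k(\bar G;B)\to H^k(G;B)\to H^{k-1}(\bar G;B),$$
induction gives $H^k(\bar G;B)=0$ for $k\le4$. So $H^5(\bar G;B)\to H^5(G;B)$ is surjective. By Lemma \ref{criteria}.c), a non-zero class in $H^5(G;B)$ vanishes on $X^{(4)}$. Lemma \ref{criteria}.a) completes the proof.
\end{proof}

\section{Circle actions and spherical manifolds}\label{SecSph}

\subsection{Localization at pairs of exceptional fibers}

Let $M$ be any Seifert manifold over an orientable base, not necessarily aspherical. We keep the notation $h$, $q_l$, $\alpha_l$ and put $\bar G:=G/\langle(h,h)\rangle$. This group acts on $X$, with $X/\bar G=X/G$.

We will use the following observation. Let $\Lambda\to\bar G$ be a homomorphism and let $F\subset\Lambda$ be a normal subgroup which fixes a vertex of $X$. Then $X^F$ is contractible and carries an action of $\Lambda/F$. Hence,
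\begin{equation}\label{factor}
H_*(\Lambda)\to H_*(X/G)\quad\text{factors through}\quad H_*(\Lambda/F).
\end{equation}

Put $\Lambda_{ij}:=\ZZ^2/\ZZ(\alpha_i,\alpha_j)$ and map it to $\bar G$ by $(a,b)\mapsto(q_i^a,q_j^b)$. With $d_{ij}:=\gcd(\alpha_i,\alpha_j)$, it holds that $\Lambda_{ij}\cong\ZZ\times\ZZ_{d_{ij}}$, so $H_6(\Lambda_{ij})$ is cyclic of order $d_{ij}$.

\begin{prop}\label{local}
The class $\mu(M)$ is a sum of classes coming from the groups $H_6(\Lambda_{ij})$ with $i\ne j$. In particular, $\mu(M)=0$ if the multiplicities are pairwise coprime.
\end{prop}
\begin{proof}
The fibers of $M$ are the orbits of a circle action. Let $Y$ be the Borel construction of the diagonal action on $M\times M$. Since $\pi_1(Y)=\bar G$, the class $\mu(M)$ comes from $H_6(Y)$.

The diagonal action is free outside the union $\Sigma$ of those products of two exceptional fibers for which $d_{ij}>1$. The orbit space is five-dimensional, so $H_6^{S^1}(M\times M,\Sigma)=0$. The Borel construction of the $(i,j)$-th component of $\Sigma$ is a classifying space for $\Lambda_{ij}$. Thus $H_6(Y)$ is generated by the images of the $H_6(\Lambda_{ij})$.

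The torsion subgroup of $\Lambda_{ii}$ acts through $(q_i,q_i)$, which fixes the vertex $1$. The quotient by this subgroup is $\ZZ$, so the terms with $i=j$ do not contribute, by \eqref{factor}.
\end{proof}

\subsection{The top obstruction for spherical manifolds}

For the rest of this section, let $M=S^3/\pi$ be spherical. By \cite[Chapter 6]{Orl} or \cite[Section 1.7]{AFW}, $\pi$ is the product of a cyclic group and one of the groups
\begin{equation}\label{list}
1,\qquad Q_{8j},\qquad \ZZ_{2n+1}\rtimes\ZZ_{2^k}\ \ (k\ge2),\qquad Q_8\rtimes\ZZ_{3^k}\ \ (k\ge1),\qquad O^*,\qquad I^*,
\end{equation}
the two factors having coprime orders. Here $O^*$ and $I^*$ are the binary octahedral and icosahedral groups. In the last three cases, $M$ is Seifert fibered over $S^2$ with multiplicities $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$, respectively.

The group $H_3(\pi)$ is cyclic of order $|\pi|$, with generator $z_M$. For a subgroup $\pi'\subset\pi$, the class of $S^3/\pi'$ is mapped to $[\pi:\pi']z_M$. In a finite subgroup of $SU(2)$, the centralizer of every element other than $\pm1$ is cyclic.

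\begin{prop}\label{quat}
If $\pi=Q_{8j}\times\ZZ_m$, then $\nu(M)=6$.
\end{prop}
\begin{proof}
By \eqref{mono}, we may assume that $\pi=Q_{8j}\subset SU(2)$. Let $\delta:\pi\to\VV$ be the abelianization, and let $x,y$ be a basis of $H^1(\VV;\FF_2)=H^1(M;\FF_2)$. Since $H_1(M)=\VV$, squaring is injective on $H^1(M;\FF_2)$. By duality, $x^2$ and $y^2$ form a basis of $H^2(M;\FF_2)$, and the ring $H^*(M;\FF_2)$ is generated by $x$ and $y$.

The group $\bar G:=G/\Delta\{\pm1\}$ acts freely outside $S_\delta$, and $d$ factors through $\bar G$. The class $xy(x+y)$ restricts to zero on \eqref{klein}, so its pullback $w\in H^3(\bar G;\FF_2)$ under $d$ vanishes on $S_\delta$. On $M\times M$, the component of $w$ of bidegree $(2,1)$ is $x^2\times y+y^2\times x\ne0$. By duality, there is a polynomial $w'$ in classes of degree one with $ww'[M\times M]\ne0$. These classes come from $\bar G$, since $-1$ lies in the kernel of $\delta$. By Lemma \ref{criteria}.c), $ww'$ vanishes on $X^{(5)}$. Now apply Lemma \ref{criteria}.a).
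\end{proof}

\begin{prop}\label{sphupper}
If $\pi$ is not of the form $Q_{8j}\times\ZZ_m$, then $\mu(M)=0$.
\end{prop}
\begin{proof}
If $\pi$ is cyclic, then $X/G$ is a classifying space for $\pi$, and $H_6(\pi)=0$. In general, $\mu(S^3/\pi')$ is mapped to $[\pi:\pi']^2\mu(M)$. So the $p$-primary part of the torsion class $\mu(M)$ vanishes whenever the Sylow $p$-subgroups are cyclic. This leaves $p=2$ and the last three cases of \eqref{list}. For the multiplicities $(2,3,3)$ and $(2,3,5)$, the claim follows from Proposition \ref{local}. In the remaining case, we pass to a subgroup of odd index and assume that $\pi=O^*\subset SU(2)$.

For the Hopf fibration of $M$ we have $h=-1$. Call an element of $O^*$ even or odd according to its image in the symmetric group $S_4$. The elements of order four form two conjugacy classes, the even and the odd ones. The fiber $s$ of multiplicity $2$ is odd of order four, and the fiber $r$ of multiplicity $4$ has order eight. By Proposition \ref{local}, it suffices to show that $H_6(\Lambda)\to H_6(X/G)$ is zero for the group $\Lambda=\ZZ^2/\ZZ(2,4)$ belonging to $(s,r)$. The pair $(r,s)$ is treated symmetrically.

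The generators $(0,1)$ and $(1,2)$ of $\Lambda\cong\ZZ\times\ZZ_2$ are mapped to $t:=(1,r)$ and $\varphi:=(s,r^2)$ in $\bar G$. Let $C$ be the centralizer of $\varphi$ in $\bar G$, and let $\zeta$ generate $H_5(\langle\varphi\rangle)$. The image of $H_6(\Lambda)$ in $H_6(\bar G)$ is generated by the image of $[t]\times\zeta\in H_1(C)\otimes H_5(\langle\varphi\rangle)$ under multiplication.

Choose $s',r'\in O^*$ of order four which invert $s$ and $r$, respectively. Then $\rho_1:=(s',r')$ and $\rho_2:=(s',r'r)$ are involutions in $C$, and $[t]=[\rho_1]+[\rho_2]$. For $\rho\in\{\rho_1,\rho_2\}$, all entries of $\rho$ and $\rho\varphi$ have order four. Since $s$ is odd and $r^2$ is even, one of these two pairs has entries of equal parity. Its entries are then conjugate, so it fixes a vertex of $X$. By \eqref{factor}, the map $H_6(\langle\rho\rangle\times\langle\varphi\rangle)\to H_6(X/G)$ factors through $H_6(\ZZ_2)=0$. Thus both classes $[\rho_i]\times\zeta$ are mapped to zero.
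\end{proof}

\subsection{Lower bounds for spherical manifolds}

Our aim is to show that $\nu(M)\ge5$ unless $M$ is $S^3$ or $\RP^3$. For $O^*$ and $I^*$ we rely on the following gap.

\begin{lemma}\label{gap}
If $M$ is spherical, then $\nu(M)\neq4$.
\end{lemma}
\begin{proof}
By \eqref{stab}, each $G_\sigma$ acts freely on $S^3$, so $H_2(G_\sigma)=0$. Hence $H_6^G(X^{(4)},X^{(3)})=\bigoplus_\sigma H_2(G_\sigma)=0$, and a class of degree six that lifts to $X^{(4)}$ lifts to $X^{(3)}$.
\end{proof}

\begin{lemma}\label{octa}
If $\pi=O^*$, then $\nu(M)\ge5$.
\end{lemma}
\begin{proof}
Let $x\in H^1(\pi;\FF_2)$ be the parity. As $H_1(M)=\ZZ_2$, we have $x^2\neq0$ on $M$, and $x^3[M]\ne0$ by duality. Every cyclic subgroup of $\pi$ has even index, so $x^3$ restricts to zero on it. Put $\bar x:=x\times1+1\times x$ and $w:=\bar x^3\cdot(1\times x^3)$. Then $w[M\times M]\ne0$. By Lemmas \ref{criteria}.a) and \ref{gap}, it suffices to show that $w$ vanishes on $X^{(3)}$.

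The class $\bar x$ is induced by the invariant cocycle $(g_0,g_1)\mapsto x(g_0^{-1}g_1)$ on $X$. Its cube is zero on the simplices with $\pi_\sigma\subset\{\pm1\}$. Let $Y\subset X^{(3)}$ be the union of $X^{(2)}$ and the three-simplices of this kind. Then the restriction of $\bar x^3$ to $X^{(3)}$ comes from
$$H^*_G(X^{(3)},Y;\FF_2)=\prod_\sigma H^{*-3}(G_\sigma;\FF_2),$$
where $\sigma$ runs through the orbits of the remaining three-simplices. Their stabilizers are cyclic, so this $H^*(G;\FF_2)$-module is annihilated by $1\times x^3$.
\end{proof}

\begin{lemma}\label{icosa}
If $\pi=I^*$, then $\nu(M)\ge5$.
\end{lemma}
\begin{proof}
Let $P\cong Q_8$ be a Sylow $2$-subgroup and put $Z:=\{\pm1\}$ and $G_P:=P\times P$. Distinct Sylow $2$-subgroups intersect in $Z$, and $\Nm(P)=P\rtimes\ZZ_3$. We use coefficients in $\FF_4=\FF_2(\omega)$.

The group $H^1(P)$ has a basis $x,y$ with $x^2+xy+y^2=0$, $x^3=y^3=0$ and $x^2y=xy^2\ne0$ on $S^3/P$. Put $a:=x+\omega y$ and $b:=x+\omega^2y$. These classes are eigenvectors of $\ZZ_3$ with non-trivial eigenvalues. They satisfy $ab=0$ and $a^3=b^3=x^2y$. Thus, for $\xi:=a\times b\in H^2(G_P)$, the class $\xi^3$ is non-zero on the fundamental class of $S^3/P\times S^3/P$. That fundamental class is the transfer of $z_M\times z_M$, and transfers preserve the property of lifting to $X^{(3)}$. By Lemma \ref{gap}, it suffices to show that $\xi^3$ vanishes on $X^{(3)}$, where $X=X(\pi)$ is now regarded as a $G_P$-complex.

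We denote the $G_P$-stabilizer of $\sigma$ by $P_\sigma$. The stabilizer of a vertex $g$ is the graph of conjugation by $g$ on $P$ if $g\in\Nm(P)$, and it is $\Delta Z$ otherwise. So every $P_\sigma$ is $\Delta Z$, cyclic of order four, or isomorphic to $P$. The last case occurs only if $\sigma$ lies in some $X(gZ)$ with $g\in\Nm(P)$.

Consider the multiplicative spectral sequence of the skeletal filtration. Its term $E_1^{j,q}$ consists of the normalized equivariant $j$-cochains on $X$ whose value on $\sigma$ lies in $H^q(P_\sigma)$. Since $ab=0$, the class $\xi$ restricts to zero on all vertex stabilizers. It therefore has filtration at least one, and we represent its leading term by a cocycle $\lambda\in E_1^{1,1}$. We will show that $\lambda\cup\lambda$ is a coboundary. Then $\xi^2$ has filtration at least three and $\xi^3$ has filtration at least four, which is the claim.

First, $(\lambda\cup\lambda)(\tau)=0$ for every two-simplex $\tau$ with $P_\tau\ne\Delta Z$. If $P_\tau\cong\ZZ_4$, this holds because products of classes of degree one vanish. If $P_\tau\cong P$, then $\tau$ lies in a complex $X(gZ)$, which is invariant under $P_\tau\times\langle(1,-1)\rangle$. The class $\xi$ is zero on this group, since $a$ and $b$ vanish on $Z$. The spectral sequence of this action is that of a product $BP\times\RP^\infty$ and degenerates at $E_1$. Hence $\lambda$ is zero on $X(gZ)$.

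Let $\iota$ generate $H^1(\Delta Z)$, and define a $G_P$-invariant cocycle $\lambda_0\in C^1(X;\FF_4)$ by $\lambda(\sigma)|_{\Delta Z}=\lambda_0(\sigma)\iota$. It vanishes on the edges with $P_\sigma\neq\Delta Z$, since homomorphisms from $\ZZ_4$ or $P$ to $\FF_4$ vanish on the element of order two. The group $H^1(X/G_P)$ consists of the homomorphisms $G_P\to\FF_4$ that vanish on all stabilizers. It is zero, because $\ZZ_3$ fixes no non-zero class in $H^1(P)$. So $\lambda_0=\delta f$ for an invariant function $f$ on the vertices.

Define $\psi\in E_1^{1,2}$ by $\psi(\sigma):=(f\cup\lambda_0)(\sigma)\,\iota^2$ if $P_\sigma=\Delta Z$, and by $\psi(\sigma):=0$ otherwise. If $P_\tau=\Delta Z$, then
$$\delta\psi(\tau)=(\lambda_0\cup\lambda_0)(\tau)\,\iota^2=(\lambda\cup\lambda)(\tau).$$
If $P_\tau\ne\Delta Z$, then $\psi$ is zero on all faces of $\tau$, so $\delta\psi(\tau)=0=(\lambda\cup\lambda)(\tau)$. Thus $\lambda\cup\lambda=\delta\psi$.
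\end{proof}

\begin{prop}\label{sphlower}
If $M$ is spherical and $|\pi|\ge3$, then $\nu(M)\ge5$.
\end{prop}
\begin{proof}
By \eqref{list}, $\pi$ retracts onto $Q_{8j}$, $O^*$, $I^*$ or a cyclic group of order $m\ge3$. A retraction is surjective on $H_3$. By \eqref{mono} and the preceding results, only $\pi=\ZZ_m$ remains, for which we use the classes of \cite{FG}.

Let $x$ generate $H^1(\pi;\ZZ_m)$ and let $y$ be its Bockstein, so that $xy[M]$ is a unit in $\ZZ_m$. Put $\bar x:=x\times1-1\times x$, and define $\bar y$ in the same way. The group $G/\Delta\pi\cong\pi$ acts freely on $X$, and $\bar x\bar y^2$ is pulled back from it. So $\bar x\bar y^2$ vanishes on $X^{(4)}$ by Lemma \ref{criteria}.c). On $M\times M$ we have $(x\times1)\bar x\bar y^2=\pm2\,xy\times xy\ne0$. Apply Lemma \ref{criteria}.a).
\end{proof}

\section{Connected sums}\label{SecSums}

In a free product, the centralizer of a non-trivial element is conjugate into a factor or is infinite cyclic. Let $\K$ consist of the conjugates of the factors and of the centralizers of those elements that are not conjugate into a factor. Distinct members of $\K$ intersect trivially. So Lemma \ref{glue} applies with $\pi_0=1$, and its complex $S$ contains all singular simplices. If $K$ is a factor, then $V_K=K\times K$. If $K$ is one of the infinite cyclic members, there are two possibilities:
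\begin{itemize}
\item $\Nm(K)=K$ and $V_K\cong\ZZ^2$;
\item $\Nm(K)$ is infinite dihedral, and $V_K$ acts properly on $\RR^2$, its non-trivial torsion elements being pairs of involutions which act by half-turns.
\end{itemize}

\subsection{Essential summands}

\begin{prop}\label{twosummands}
Let $M'$ and $M''$ be three-manifolds, each of which is aspherical or spherical. If there is a prime $p$ such that $z_{M'}$ and $z_{M''}$ are both non-zero modulo $p$, then $\nu(M'\#M'')=6$.
\end{prop}
\begin{proof}
Write $\pi=\pi'*\pi''$ and $z=z_{M'}+z_{M''}$. Choose $u'\in H^3(\pi';\FF_p)$ and $u''\in H^3(\pi'';\FF_p)$ which are non-zero on $z_{M'}$ and $z_{M''}$, and pull them back to $\pi$ by the retractions.

The class $u'$ is non-zero on a subgroup of order two only if $p=2$ and $\pi'$ is finite of order $2$ modulo $4$. In that case there is $x'\in H^1(\pi';\FF_2)$ which is non-zero on every involution, and $u'=x'^3$. The same holds for $u''$. If both classes are of this exceptional kind, put $u:=u'\times u''+x'^2\times x''^4$. Otherwise, put $u:=u'\times u''$.

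Then $u(z\times z)\neq0$. The class $u$ is zero on $\Delta\pi$, because products of classes of positive degree from different factors vanish. It is zero on $\pi'\times\pi'$, on $\pi''\times\pi''$ and on every subgroup isomorphic to $\ZZ^2$. Every involution of $\pi$ is conjugate into a factor, so by construction $u$ is zero on each subgroup generated by a pair of involutions. By Lemma \ref{isolated}, it is zero on the remaining groups $V_K$. The claim follows from Lemma \ref{glue}.b) and Lemma \ref{criteria}.
\end{proof}

\begin{prop}\label{onesummand}
Let $M=M'\#\big(\#_k(S^1\times S^2)\big)$ with $k\ge1$, where $M'$ is $\RP^3$ or $T^3$. Then $\TC(M)\ge6$.
\end{prop}
\begin{proof}
We use coefficients in $\FF_2$ and write $\pi=\pi'*F$ with $F$ free. Choose $u\in H^3(\pi')$, $x\in H^1(F)$ and $y\in H^2(M)$ such that both $u$ and $xy$ are non-zero on $[M]$.

The class $u\times x\in H^4(G)$ is zero on $\Delta\pi$, $\pi'\times\pi'$, $F\times F$ and every $\ZZ^2$. It is also zero on $V_K$ if $\Nm(K)$ is dihedral, since $x$ vanishes on groups generated by torsion elements. By Lemmas \ref{glue}.b) and \ref{criteria}.c), it vanishes on $X^{(3)}$.

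Suppose that $M\times M=U_0\cup\dots\cup U_4$, with a section of the path fibration over each $U_i$. By \eqref{nerve}, $u\times x$ restricts to zero on $U_0\cup\dots\cup U_3$. The class $y\times1+1\times y$ restricts to zero on $U_4$. So the product of the two classes vanishes. But this product is $u\times xy\ne0$.
\end{proof}

\subsection{Free fundamental groups}

If $\pi$ is free, then $z_M=0$, and $\nu$ gives no information. We combine the singular set with the second homotopy group instead.

\begin{prop}\label{free}
If $M=\#_k(S^1\times S^2)$ with $k\ge2$, then $\TC(M)=5$.
\end{prop}
\begin{proof}
Since $\cat(M)=3$, it holds that $\TC(M)\le5$. For the lower bound, put $\Pi:=H_2(\widetilde M;\QQ)\cong H^1(\pi;\QQ\pi)$. This is the space of locally constant rational functions on the Cantor set $\partial\pi$ of ends, modulo constants.

\emph{Step 1. An element $\gamma\ne1$ of $\pi$ fixes no non-zero vector of $\Pi$ or $\Pi\otimes\Pi$.} It suffices to show that $\gamma$ has no non-zero invariant subspace of finite dimension in $\Pi$. The functions representing such a subspace are constant on the pieces of one finite clopen partition of $\partial\pi$. High powers of $\gamma$ move any two points other than the repelling fixed point into the same piece. By invariance, the functions are constant on the complement of that point, and hence everywhere.

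\emph{Step 2. A non-zero relative class.} As $\pi$ has cohomological dimension one, there is $y\in H^2(M;\Pi)$ whose pullback to $H^2(\widetilde M;\Pi)=\mathrm{Hom}(\Pi,\Pi)$ is the identity. By duality, $y\cap[M]$ is non-zero in $H_1(M;\Pi)=H_1(\pi;\Pi)$. Put $y_i:=\pr_i^*y$. By the K\"unneth theorem, the image $\theta\in H_2(G;\Pi\otimes\Pi)$ of $y_1y_2\cap[M\times M]$ is non-zero.

Let $S\subset X$ be the union of the $X(gK)$, where $K$ runs through the maximal cyclic subgroups. It consists of the singular simplices and contains $X^{(1)}$. We have $H_2(\Delta\pi;\Pi\otimes\Pi)=0$. Moreover, $H_2(K\times K;\Pi\otimes\Pi)$ and $H_1(\Delta K;\Pi\otimes\Pi)$ are spaces of invariant vectors, so they vanish by Step 1. Lemma \ref{glue}.a) gives $H_2^G(S;\Pi\otimes\Pi)=0$. Therefore $\theta$ has non-zero image in $H^G_2(X,S;\Pi\otimes\Pi)$.

\emph{Step 3. Four domains do not suffice.} Suppose that $\TC(M)\le4$, and form $W\to J\to X^{(3)}$ as in \eqref{nerve}. Let $W_j$ be the part of $W$ over the union of the $j$-skeleton of $J$ and the preimage of $S$. Then $W_3=W$, and $W_1$ is mapped to $S$. For $j\in\{2,3\}$ and any coefficients $B$,
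$$H^G_*(W_j,W_{j-1};B)=\bigoplus_\sigma H_{*-j}(\widetilde U_\sigma;B),$$
where $\sigma$ runs through the orbits of the $j$-simplices of $J$ that are not mapped to $S$. Such a simplex has two vertices with labels $g\ne g'$. By \eqref{htpy}, the image of $H_2(\widetilde U_\sigma;\QQ)$ in $\Pi$ under either projection is fixed pointwise by a non-trivial element of $\pi$. It is zero by Step 1. So $y_1$ and $y_2$ restrict to zero on $\widetilde U_\sigma$, and their cap products annihilate the groups above.

It follows that $y_2\cap[M\times M]\in H_4^G(W_3,W_1;\Pi)$ comes from $H^G_4(W_2,W_1;\Pi)$, and that its cap product with $y_1$ is zero. Hence $\theta$ is mapped to zero in $H_2^G(X,S;\Pi\otimes\Pi)$, contradicting Step 2.
\end{proof}

\section{The classification and its consequences}\label{SecProof}

\begin{proof}[Proof of Theorem \ref{main}]
A connected Lie group has $\TC=\cat$, see \cite{Far2}. This settles $S^3$, $\RP^3$ and $T^3$. The value $\TC(S^1\times S^2)=4$ follows from the product inequality and the zero-divisor cup length bound of \cite{Far}. Part (3) is Proposition \ref{free}.

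In the remaining cases, write $M=M_1\#\dots\#M_r\#\big(\#_k(S^1\times S^2)\big)$ with $r\ge1$, where each $M_i$ is aspherical, or spherical and not $S^3$. Then $z_M=z_1+\dots+z_r$ with $z_i:=z_{M_i}$. By \eqref{mono}, $\nu(M)\ge\nu(M_i)$ for all $i$, and $\nu(M)\geq\nu(M_i\#M_j)$ for $i\neq j$.

Assume that $M$ is not of the form described in (4). Then one of the following occurs.
\begin{itemize}
\item Some $M_i$ is aspherical and not of type (a). Then $\nu(M_i)=6$ by one of Propositions \ref{nonseifert}, \ref{nonorbase}, \ref{HW} and \ref{noncoprime}.
\item Some $M_i$ has fundamental group $Q_{8j}\times\ZZ_m$. Then $\nu(M_i)=6$ by Proposition \ref{quat}.
\item There are $i\ne j$ such that $M_i$ and $M_j$ are not a pair of spherical manifolds with groups of coprime orders. Then $z_i$ and $z_j$ are non-zero modulo a common prime, and $\nu(M_i\#M_j)=6$ by Proposition \ref{twosummands}.
\end{itemize}
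In each case $\nu(M)=6$, so $\TC(M)=7$ by Proposition \ref{bounds}.

Assume now that $M$ is of the form described in (4). For $i\ne j$, the classes $z_i$ and $z_j$ have coprime orders, so $z_i\times z_j=0$. Thus $\mu(M)$ is the sum of the images of the $\mu(M_i)$. These vanish by Propositions \ref{local} and \ref{sphupper}, and therefore $\TC(M)\le6$. If some $M_i$ is neither $\RP^3$ nor $T^3$, then $\nu(M)\ge5$ by Proposition \ref{coprime} or \ref{sphlower}, which gives $\TC(M)\ge6$. Otherwise $r=1$, and $k\ge1$ because $M$ is not listed in (2). Then $\TC(M)\ge6$ by Proposition \ref{onesummand}.
\end{proof}

\begin{cor}\label{final}
Let $M$ and $N$ be closed connected oriented three-manifolds.
\begin{enumerate}[a)]
\item If $\pi_1(M)\cong\pi_1(N)$, then $\TC(M)=\TC(N)$.
\item $\TC(M)=\cat(M)$ if and only if $M$ is diffeomorphic to a Lie group.
\item If there is a map $M\to N$ of degree one, then $\TC(M)\ge\TC(N)$.
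\end{enumerate}
\end{cor}
\begin{proof}
The fundamental group determines the number of summands $S^1\times S^2$, the groups of the spherical summands, and the aspherical summands up to diffeomorphism \cite[Section 2.1]{AFW}. This shows a). Part b) follows by comparing Theorem \ref{main} with \cite{GG}.

In c), the map is surjective on fundamental groups and takes $z_M$ to $z_N$, so $\nu(M)\ge\nu(N)$. We go through the possible values of $\TC(N)>2$. If it is $4$, then $M\neq S^3$. If it is $5$, then $\pi_1(M)$ is not abelian. If it is $7$, then $\nu(N)=6$ by the proof of Theorem \ref{main}. In these three cases the claim follows.

If $\TC(N)=6$, then $z_N\ne0$, so $\pi_1(M)$ is not free. Thus $\TC(M)<6$ would force $M$ to be $\RP^3$ or $T^3$, and $\nu(M)\le3$. Then $\pi_1(N)$ would be abelian, so $N$ would be a lens space with $|\pi_1(N)|\ge3$. This contradicts Proposition \ref{sphlower}.
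\end{proof}

\end{document}
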